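\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\e{{\rm e}}
\newcommand\dd{{\rm d}}
\newcommand\de{\partial}
\newcommand\TT{\mathbb T}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\one{\mathbf 1}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cF{\mathcal F}
\newcommand\cN{\mathcal N}
\newcommand\cT{\mathcal T}
\newcommand\cW{\mathcal W}
\newcommand\cY{\mathcal Y}
\newcommand\fm{\mathfrak m}
\newcommand\fn{\mathfrak n}
\newcommand\fk{\mathfrak k}
\newcommand\sd{\mathsf d}
\newcommand\bh{\mathbf h}
\newcommand\hU{\widehat U}
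\newcommand\lo{{\rm lo}}
\newcommand\app{{\rm app}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jap}[1]{\langle #1\rangle}

\begin{document}

\title[The sharp threshold for rotating Couette flow]{The sharp Sobolev threshold for three-dimensional rotating Couette flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q35, 76D05, 76E07, 76U60}

\begin{abstract}
We determine the Sobolev stability threshold of Couette flow in the $3d$ Navier-Stokes-Coriolis equations on $\TT\times\RR\times\TT$, for all rotation speeds in the linearly stable range. Perturbations of size $c\nu^{2/3}$ in $H^s$, $s>7/2$, stay of their initial size and undergo inviscid damping and enhanced dissipation. There is no logarithmic loss, and no localization or mean-zero condition is needed. The best exponent known before was $5/6$. Conversely, for every $s$ and every small $\delta>0$ we construct perturbations of size $\nu^{2/3-\delta}$ in $H^s$ whose $L^2$ norm grows to $\nu^{1/2+\delta}$. Stability rests on a null structure of inertial wave triads and on a time-integrated form of inviscid damping. The growth is produced by a long chain of three-dimensional echoes.
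\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We consider a viscous incompressible fluid in $\TT\times\RR\times\TT$, $\TT=\RR/2\pi\ZZ$, in a frame that rotates about $\vec e_3$. Its velocity obeys the Navier-Stokes-Coriolis system
\begin{equation}\label{eq:NSC}
\de_tV+V\cdot\nabla V+\beta\vec e_3\times V-\nu\Delta V+\nabla\Pi=0,\qquad\nabla\cdot V=0,
\end{equation}
with viscosity $0<\nu\le1$ and rotation speed $\beta\in\RR$. Couette flow $V=(y,0,0)$, $\Pi=-\beta y^2/2$, is a steady state, and a perturbation $u=(u^1,u^2,u^3)$ of it solves
\begin{equation}\label{eq:pert}
\de_tu+y\de_xu+u^2\vec e_1+\beta\vec e_3\times u-\nu\Delta u+\nabla P=-u\cdot\nabla u,\qquad\nabla\cdot u=0.
\end{equation}
We write $u_0$ for the average of $u$ in $x$ (the zero modes) and $u_{\neq}=u-u_0$ (the nonzero modes). Regularity is measured in the frame moving with the shear:
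\[
U(t,x,y,z):=u(t,x+ty,y,z),\qquad\nabla_L:=(\de_x,\de_y-t\de_x,\de_z).
\]

The linearization of \eqref{eq:pert} was classified by Coti Zelati, Del Zotto and Widmayer \cite{CZDZW25} in terms of the Bradshaw-Richardson number
\[
B_\beta:=\beta(\beta-1).
\]
For small $\nu$, the zero modes grow exponentially if $B_\beta<0$, and they exhibit lift-up if $B_\beta=0$. If $B_\beta>0$ the flow is linearly stable, and the question is how large a perturbation can be, in terms of $\nu$, before the linear bounds fail. The two theorems below show that the critical size is $\nu^{2/3}$.

\begin{theorem}[Nonlinear stability]\label{thm:stab}
Let $s>\frac72$ and $B_*>0$. There are $c,C>0$, depending only on $s$ and $B_*$, with the following property. If $B_\beta\ge B_*$, $0<\nu\le1$, and $u(0)$ is divergence-free with
\[
\eps:=\norm{u(0)}_{H^s}\le c\,\nu^{\frac23},
\]
then \eqref{eq:pert} has a unique global solution with $U\in C([0,\infty);H^s)$, and it satisfies:
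\begin{enumerate}
\item Energy bound:
\[
\norm{U}_{L^\infty_tH^{s-1}}+\nu^{\frac16}\norm{U_{\neq}}_{L^2_tH^{s-1}}+\nu^{\frac12}\norm{\nabla_LU}_{L^2_tH^{s-1}}\le C\eps.
\]
\item Inviscid damping and enhanced dissipation:
\[
\norm{U_{\neq}(t)}_{H^{s-1}}+\jap t\norm{U^2_{\neq}(t)}_{H^{s-2}}\le C\e^{-\nu^{1/3}t}\eps.
\]
\item Zero modes:
\[
\norm{u_0}_{L^\infty_tH^s}+\nu^{\frac12}\norm{\nabla u_0}_{L^2_tH^s}\le C\eps.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Growth above the threshold]\label{thm:inst}
Let $B_\beta>0$, $s\in\mathbb N$ and $0<\delta<\frac1{12}$. For all sufficiently small $\nu$ there are a time $T\le\nu^{-1/3}$ and a real, divergence-free Schwartz datum $u(0)$ with vanishing $x$-average, such that the solution of \eqref{eq:pert} is smooth on $[0,T]$ and
\[
\norm{u(0)}_{H^s\cap W^{s,1}}\le\nu^{\frac23-\delta},\qquad\norm{u^2_{\neq}(T)}_{L^2}\ge\nu^{\frac12+\delta}.
\]
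\end{theorem}

\begin{remark}
\leavevmode
\begin{enumerate}
\item By Theorem \ref{thm:inst}, even the bound $\sup_t\norm{u(t)}_{L^2}\le C\norm{u(0)}_{H^s\cap W^{s,1}}$ is false on the ball of radius $\nu^\gamma$ for any $\gamma<\frac23$, however large $s$ is. As $\gamma$ crosses $\frac23$, the possible amplification jumps from $O(1)$ to at least $\nu^{-1/6+}$.
\item The constants in Theorem \ref{thm:stab} are uniform as $|\beta|\to\infty$. In Theorem \ref{thm:inst}, $\beta$ is fixed as $\nu\to0$, so we do not exclude a better threshold when $|\beta|$ grows with $\nu^{-1}$.
\item Theorem \ref{thm:inst} concerns transient growth. It makes no claim about the solution after time $T$, or about turbulence. We also leave open the sizes between $c\nu^{2/3}$ and $\nu^{2/3-o(1)}$.
\item The pointwise dispersive bounds for $u_0$ obtained in \cite{CZDZW25,LSWWZ} are neither used nor reproved here.
\end{enumerate}
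\end{remark}

\subsubsection*{Context}
Without rotation, stability in Sobolev spaces is known for perturbations of size $\nu^{3/2}$ by Bedrossian, Germain and Masmoudi \cite{BGM17}, and of size $\nu$ by Wei and Zhang \cite{WZ21}. The obstruction to going further is lift-up. In two dimensions the known exponent is $\frac13$ \cite{MZ22,WZ23}. That a wave mechanism can bring the three-dimensional exponent below $1$ was first shown for stratified flow in \cite{CZDZW24}.

\subsubsection*{Thresholds with rotation}
For \eqref{eq:pert} with $B_\beta>0$, Huang, Sun and Xu \cite{HSX} obtained the exponent $1$. In \cite{CZDZW25} this was lowered to $\frac89$, and to $\frac56$ when $B_\beta\gtrsim\nu^{-1}$, for data in $H^{5+}\cap W^{6,1}$ with vanishing mean in $(x,z)$. The best result on $\TT\times\RR\times\TT$ that we know of is due to Li, Sun, Wang, Wei and Zhang \cite{LSWWZ}. Using Strichartz estimates, they reach $\frac56$ for all $B_\beta>0$, with smallness of $(1+\de_z)u(0)$ in $H^5$ and no condition on the mean. On $\TT\times\RR^2$, where dispersion is stronger, they reach every exponent above $\frac23$, and they put forward $\frac23$ as the natural conjecture. Their estimate of the nonzero modes, which builds on \cite{K25}, loses a logarithm at $\frac23$.

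Huang, Luo, Sun, Wu and Xu \cite{HLSWX} recently treated the rotating Boussinesq system with a nonzero vertical stratification. For $B_\beta>\frac14$ different from the squared buoyancy frequency, they prove stability at size $\nu^{2/3}|\log\nu|^{-1-}$. They control the zero modes by a cubic energy correction that is cut off near resonance, and they bound the remainder by a change of variables involving group velocities. Section \ref{sec:zero} uses this scheme, which belongs to the circle of normal forms and space-time resonances \cite{S85,GMS09}. Their wave frequencies are bounded away from zero, and their theorem does not cover \eqref{eq:pert}. The resonance analysis needed without stratification is supplied here by Lemma \ref{lem:null}.

\subsubsection*{Echoes and lower bounds}
Echo chains were used to produce growth by Bedrossian \cite{B21} for the Vlasov equation and by Deng and Masmoudi \cite{DM23} for $2d$ Euler; see also the recent work \cite{ZZ26} on the Vlasov-Poisson-Landau equation. We follow Deng and Zillinger \cite{DZ21} in viewing the chain as a linear instability of a low-frequency traveling wave. We then pass to the nonlinear problem through an analytic expansion, in the spirit of M\'etivier \cite{M05}, and correct the approximate solution as in Grenier's method \cite{G00}. A viscous threshold for $2d$ Couette flow in low regularity was shown to be optimal in \cite{LMZ24}. We know of no earlier instability result matching a threshold for \eqref{eq:pert} with $B_\beta>0$.

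\subsection{Structure of the equations and choice of unknowns}
From now on $B_\beta>0$. We set
\[
\alpha:=\operatorname{sgn}(\beta)\sqrt{B_\beta},\qquad b:=\frac\beta{\beta-1}>0.
\]
Then $\sqrt b\,(\beta-1)=\beta/\sqrt b=\alpha$ and $b+b^{-1}=2+B_\beta^{-1}$. For a frequency $\xi=(k,\eta,l)\in\ZZ\times\RR\times\ZZ$ let
\[
h:=\eta-kt,\qquad\xi_t:=(k,h,l),\qquad p:=|\xi_t|^2,\qquad\varkappa:=\sqrt{k^2+l^2}.
\]
In the moving frame the linearized equations decouple in $\xi$. Let $v(t)\perp\xi_t$ be a Fourier mode of the inviscid linearized problem, driven by a force $f(t)\in\mathbb C^3$. If $k=l=0$, then $v^2=0$ and $\dot v^j=f^j$ for $j=1,3$. Otherwise we use, as in \cite{CZDZW25}, the Fourier transforms of $\Delta u^2$ and $\de_zu^1-\de_xu^3$, namely
\[
q:=-p\,v^2,\qquad\omega:=i(lv^1-kv^3).
\]
Eliminating the pressure gives
\begin{equation}\label{eq:qw}
\begin{aligned}
\dot q&=-i\beta l\omega+F_q,&F_q&:=-\varkappa^2f^2+h(kf^1+lf^3),\\
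\dot\omega&=i(\beta-1)lv^2+F_\omega,\qquad&F_\omega&:=i(lf^1-kf^3).
\end{aligned}
\end{equation}
By incompressibility,
\begin{equation}\label{eq:rec}
\varkappa^2v^1=-khv^2-il\omega,\qquad\varkappa^2v^3=-lhv^2+ik\omega,\qquad\varkappa^2|v|^2=p|v^2|^2+|\omega|^2.
\end{equation}
Let $S(t,\tau):\xi_\tau^\perp\to\xi_t^\perp$ be the propagator of the unforced problem, and let $\mathbb P_\tau$ be the orthogonal projection onto $\xi_\tau^\perp$. Then \eqref{eq:pert} reads
\begin{equation}\label{eq:duh}
\begin{gathered}
\hU(t)=\e^{-\nu\int_0^tp}S(t,0)\widehat u(0)+\widehat{\cB(U,U)}(t),\\
\widehat{\cB(U,V)}(t):=-\int_0^t\e^{-\nu\int_\tau^tp}S(t,\tau)\mathbb P_\tau\widehat{U\cdot\nabla_LV}(\tau)\,\dd\tau.
\end{gathered}
\end{equation}

For the zero modes we use $w:=(\sqrt b\,u^1_0,u^2_0,u^3_0)$. It solves the rotating Navier-Stokes equations without shear:
\begin{equation}\label{eq:w}
\de_tw+\alpha\vec e_3\times w-\nu\Delta w+\nabla P_0=-w\cdot\nabla w+F,\qquad\nabla\cdot w=0,
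\end{equation}
where $F:=-\operatorname{diag}(\sqrt b,1,1)(U_{\neq}\cdot\nabla_LU_{\neq})_0$.

\subsection{Bootstrap for Theorem \ref{thm:stab}}
Define
\begin{equation}\label{eq:rho}
\rho(t,\xi):=1+\min_{0\le\tau\le t}|\xi_\tau|,\qquad\cA(t,\xi):=\rho(t,\xi)\jap\xi^{s-1},\qquad\theta(t):=\e^{\nu^{1/3}t}.
\end{equation}
The ratio $\rho/|\xi_t|$ plays the role of the multiplier $m$ of \cite{BGM17}, without its viscous cutoff; compare also \cite[Lemma 3.1]{HLSWX}. Note that $\cA\sim\jap\xi^s$ if $t=0$ or $k=0$. On a time interval $[0,T]$ we set $\cN:=\cN_{\neq}+\cN_0$, where
\begin{align*}
\cN_{\neq}&:=\norm{\theta\cA\hU_{\neq}}_{L^2_\xi L^\infty_t}+\nu^{\frac12}\norm{\theta|\xi_t|\cA\hU_{\neq}}_{L^2_\xi L^2_t}+\norm{\theta^{\frac12}\jap\xi^{s-1}\hU^2_{\neq}}_{L^2_\xi L^1_t},\\
\cN_0&:=\norm w_{L^\infty_tH^s}+\nu^{\frac12}\norm{\nabla w}_{L^2_tH^s}.
\end{align*}
In $L^2_\xi L^r_t$ the time norm is taken first, as in the spaces of Chemin and Lerner \cite{CL95}.

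\begin{theorem}[Bootstrap]\label{thm:boot}
Let $s>\frac72$ and $B_\beta\ge B_*$. There is $C_0=C_0(s,B_*)$ such that every solution on $[0,T]$ with $\cN\le\nu^{2/3}$ satisfies
\[
\cN^2\le C_0\big(\eps^2+\nu^{-\frac23}\cN^3\big).
\]
\end{theorem}

Theorem \ref{thm:stab} is deduced as follows. On bounded time intervals, the equation for $U$ is a uniformly parabolic system whose remaining linear terms are bounded Fourier multipliers. By the usual local theory it has a unique maximal solution in $C_tH^s\cap L^2_{t,\rm loc}H^{s+1}$, which continues as long as $\norm U_{L^\infty}$ stays bounded. Since $U\cdot\nabla_LU\in L^2_{t,\rm loc}H^s$, formula \eqref{eq:duh} and dominated convergence show that $\cN$ is finite and continuous in $T$. At $T=0$ we have $\cN\lesssim\eps$. If $c$ is small, a continuity argument gives $\cN\lesssim\eps$ for all $T$, and so the solution is global. All the stated bounds are contained in $\cN\lesssim\eps$, except for the one on $U^2_{\neq}$. For that we use \eqref{eq:rec} and $\jap t\lesssim\jap\xi|\xi_t|$ for $k\ne0$, which give $\jap t|\hU^2|\lesssim\jap\xi\rho|\hU|$.

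\begin{proof}[Overview of the proofs]\renewcommand{\qedsymbol}{}
The weight $\rho$ is subadditive, except when the two interacting frequencies have streamwise wavenumbers of opposite sign. The subadditive part of the nonlinearity is absorbed by dissipation at the cost $\nu^{-1/6}\nu^{-1/2}$. The remaining part is the echo. It costs $t^2\sim\nu^{-2/3}$ times the time integral of $|\hU^2|$. Although $\hU^2$ may decay almost as slowly as $1/t$, Lemma \ref{lem:lin} shows that this integral is bounded without a logarithm.

The zero modes live until time $\nu^{-1}$. Lemma \ref{lem:null} shows that a triad which is resonant and whose three waves have the same group velocity is collinear, and collinear triads do not interact. This allows a cubic correction of the energy whose errors are absorbed when $\eps\ll\nu^{2/3}$.

For Theorem \ref{thm:inst} we take a background wave of amplitude slightly above $\nu^{2/3}$ and add a tiny seed at frequency $\eta=\nu^{-1/3}$. Each echo amplifies the seed by a small power of $\nu^{-1}$, so a long enough chain overcomes any Sobolev weight. The main work is to control all the harmonics generated along the way.
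\end{proof}

\subsection{Additional notation}
Integrals $\dd\xi$ include the sums over $k$ and $l$. The Fourier transform is normalized so that products become convolutions, and Sobolev norms are defined on the Fourier side. We write $\jap x=(1+|x|^2)^{1/2}$ and $x_\pm=\max(\pm x,0)$. In convolutions $\xi=\xi'+\xi''$. Primes mark evaluation at $\xi'$ or $\xi''$, and $\xi_\lo$ is the shorter of these two frequencies. Young's inequality gives
\begin{equation}\label{eq:young}
\Big\|\int\jap{\xi_\lo}^{-n}f(\xi')g(\xi'')\,\dd\xi'\Big\|_{L^2_\xi}\lesssim\norm f_{L^2}\norm g_{L^2},\qquad n>\tfrac32.
\end{equation}
In Sections \ref{sec:lin} and \ref{sec:nonlin}, implicit constants depend only on $s$ and $B_*$.

\section{Linear analysis}\label{sec:lin}

\subsection{Dynamics of the zero modes}\label{ssec:waves}
We identify $\zeta=(\eta,l)$ with $(0,\eta,l)$. For $\zeta\ne0$ and $\iota=\pm1$ consider the helical vectors (see \cite{W92})
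\[
\bh_\iota(\zeta):=\frac{\vec e_1+i\iota\,n(\zeta)}{\sqrt2},\qquad n(\zeta):=\frac{(0,l,-\eta)}{|\zeta|}.
\]
They form an orthonormal basis of $\zeta^\perp$ and satisfy
\[
\bh_\iota(-\zeta)=\overline{\bh_\iota(\zeta)}=\bh_{-\iota}(\zeta),\qquad i\zeta\times\bh_\iota=\iota|\zeta|\bh_\iota,\qquad\bh_\iota\times\overline{\bh_\iota}=-i\iota\zeta/|\zeta|.
\]
With $\widehat w=\sum_\iota a_\iota\bh_\iota$, equation \eqref{eq:w} becomes
\begin{equation}\label{eq:a}
\de_ta_\iota=(i\Omega_\iota-\nu|\zeta|^2)a_\iota+N_\iota+F_\iota,\qquad\Omega_\iota(\zeta):=\frac{\alpha\iota l}{|\zeta|},
\end{equation}
where $N_\iota$ and $F_\iota$ are the helical components of $-w\cdot\nabla w$ and $F$. The modes with $l=0$ are included and have $\Omega_\iota=0$.

A \emph{triad} consists of nonzero frequencies with $\zeta_1+\zeta_2+\zeta_3=0$, together with signs $\iota_1,\iota_2,\iota_3$. We put $\Omega_j=\Omega_{\iota_j}(\zeta_j)$ and denote the group velocities by $c_j=\de_\eta\Omega_{\iota_j}(\zeta_j)$. Further,
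\begin{gather*}
\Phi:=\Omega_1+\Omega_2+\Omega_3,\qquad\Gamma:=\max_{i,j}|c_i-c_j|,\qquad\sd:=\eta_1l_2-\eta_2l_1,\\
K:=\max_j|\zeta_j|,\qquad\kappa:=\min_j|\zeta_j|.
\end{gather*}
The quantity $\sd$ is invariant under cyclic permutations, and $|\sd|\le K\kappa$. If $\sd\ne0$, then at least two of the $l_j$ are nonzero. In that case the two longest frequencies both have length at least $\max(1,K/2)$.

\begin{lemma}[Space-time resonant triads are collinear]\label{lem:null}
Every triad satisfies
\[
|\alpha|\,\sd^2\le4K^5\kappa\,(|\Phi|+\Gamma).
\]
\end{lemma}

\begin{proof}
Assume $\sd\ne0$ and read indices modulo $3$. Since $c_j|\zeta_j|^2=-\Omega_j\eta_j$ and $\sum\eta_j=\sum l_j=0$, we have
\[
\sum_jc_j|\zeta_j|^2\eta_{j+1}\eta_{j+2}=-\Phi\,\eta_1\eta_2\eta_3,\qquad\sum_j|\zeta_j|^2\eta_{j+1}\eta_{j+2}=\sum_jl_j^2\eta_{j+1}\eta_{j+2}=-\sd^2.
\]
Hence, for each $i$,
\[
c_i\,\sd^2=\Phi\,\eta_1\eta_2\eta_3+\sum_{j\ne i}(c_j-c_i)|\zeta_j|^2\eta_{j+1}\eta_{j+2}.
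\]
Let $\bar\eta=\max|\eta_j|>0$. Since $K\ge1$, the right-hand side is at most $2\bar\eta K^2\kappa(|\Phi|+\Gamma)$ in modulus. At least two indices have $|\eta_j|\ge\bar\eta/2$, and at least two have $l_j\ne0$, so some $i$ has both properties. For this index, $|c_i|=|\alpha l_i\eta_i||\zeta_i|^{-3}\ge|\alpha|\bar\eta/(2K^3)$, and the claim follows.
\end{proof}

\subsection{Dynamics of the nonzero modes}
We start with the properties of $\rho$.

\begin{lemma}\label{lem:rho}
For $0\le\tau\le t$ we have
\[
\varkappa\le\rho(t),\qquad|\xi_t|\le(1+t)\rho(t),\qquad\rho(\tau)\le(1+t-\tau)\rho(t).
\]
Moreover, with $\fk:=\min(|k'|,|k''|)$,
\begin{equation}\label{eq:subadd}
\rho(t,\xi'+\xi'')\le\rho(t,\xi')+\rho(t,\xi'')+t\,\fk\,\one_{k'k''<0}.
\end{equation}
\end{lemma}

\begin{proof}
The first three bounds follow from $|\xi_t-\xi_\tau|=|k||t-\tau|$ and $|k|\le\varkappa\le|\xi_\tau|$. For \eqref{eq:subadd}, let $\tau',\tau''\in[0,t]$ realize the minima for $\xi'$ and $\xi''$. The case $k'=k''=0$ is trivial. If $k'k''\ge0$ and $k\neq0$, then $\tau=(k'\tau'+k''\tau'')/k$ lies in $[0,t]$, and $\xi_\tau=\xi'_{\tau'}+\xi''_{\tau''}$. If $k'k''<0$ and, say, $|k''|\le|k'|$, we use $\xi_{\tau'}=\xi'_{\tau'}+\xi''_{\tau''}+k''(\tau''-\tau')\vec e_2$.
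\end{proof}

\begin{lemma}[Propagator bounds]\label{lem:lin}
Let $v(t)=S(t,\tau)v(\tau)$ for $t\ge\tau\ge0$. Then
\begin{align}
\rho(t)|v(t)|&\lesssim\rho(\tau)|v(\tau)|\qquad\text{for all }\xi,\label{eq:lin1}\\
\int_\tau^\infty|v^2(t)|\,\dd t&\lesssim\rho(\tau)|v(\tau)|\qquad\text{if }k\ne0.\label{eq:lin2}
\end{align}
\end{lemma}

\begin{proof}
If $k=l=0$, then $v$ is constant. Otherwise let $E=|q|^2/p+b|\omega|^2$, so that $E\sim\varkappa^2|v|^2$ by \eqref{eq:rec}. From \eqref{eq:qw} we get $\dot E=-\dot p|q|^2/p^2$. As $p$ is convex in $t$, the function $(\rho-1)^2$ equals $p$ while $\dot p<0$, and is constant afterwards. So $(\rho-1)^2E$ is nonincreasing, which proves \eqref{eq:lin1}.

Now let $k\ne0$ and $t_1=\eta/k+\varkappa/|k|$. For $t\le t_1$ we have $\rho\gtrsim\sqrt p$. Then \eqref{eq:rec} and \eqref{eq:lin1} give $|v^2|\lesssim\varkappa p^{-1}\rho(\tau)|v(\tau)|$, and $\int_\RR\varkappa p^{-1}\dd t=\pi/|k|$. By \eqref{eq:lin1}, it therefore remains to prove
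\begin{equation}\label{eq:post}
\int_\tau^\infty|v^2|\,\dd t\lesssim E(\tau)^{\frac12}\qquad\text{for }\tau\ge t_1.
\end{equation}
Substitute $t=\eta/k+\varkappa|k|^{-1}\sinh r$, and put $Y=q/\sqrt p$, $Z=i\sqrt b\,\omega$ and $a=\alpha l/|k|$. Then $E=|Y|^2+|Z|^2$ and $|v^2|\,\dd t=|k|^{-1}|Y|\,\dd r$. The system becomes a damped oscillator:
\[
\de_rZ=aY,\qquad\de_rY=-Y\tanh r-aZ,\qquad\tfrac12\le\tanh r\le1.
\]
In particular,
\begin{equation}\label{eq:Y}
\int|Y|\,\dd r\le2E(\tau)^{\frac12}+2|a|\int|Z|\,\dd r.
\end{equation}
This settles the case $l=0$. For $l\ne0$ let $d=\frac14\min(a^2,1)$ and $\widetilde E=E+\frac da\operatorname{Re}(Z\overline Y)$, so that $|\widetilde E-E|\le E/8$. We compute
\[
\de_r\widetilde E\le-|Y|^2+d|Y|^2-d|Z|^2+\frac d{|a|}|Z||Y|\le-\frac58|Y|^2-\frac d2|Z|^2\le-\frac d3\widetilde E.
\]
Hence $\int E^{1/2}\dd r\lesssim d^{-1}E(\tau)^{1/2}$. We use this directly if $|a|\ge1$, and through \eqref{eq:Y} if $|a|<1$. In both cases $\int|Y|\,\dd r\lesssim(1+|a|^{-1})E(\tau)^{1/2}$. Since $|ka|=|\alpha l|\ge\sqrt{B_*}$, we obtain \eqref{eq:post}.
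\end{proof}

\section{Nonlinear analysis}\label{sec:nonlin}
In this section we assume $\cN\le\nu^{2/3}$. Theorem \ref{thm:boot} is the combination of Propositions \ref{prop:neq} and \ref{prop:zero}.

\subsection{Nonzero modes}

\begin{lemma}\label{lem:duh}
If $\theta\cA|\widehat{U\cdot\nabla_LU}|\le g_1+g_2$ for $k\ne0$, with $g_1,g_2\ge0$, then
\[
\cN_{\neq}\lesssim\eps+\norm{g_1}_{L^2_\xi L^1_t}+\nu^{-\frac16}\norm{g_2}_{L^2_\xi L^2_t}.
\]
\end{lemma}

\begin{proof}
Fix $\xi$ with $k\ne0$. Since $\int_\tau^tp\ge(t-\tau)^3/12$, we have $\e^{-\frac\nu2\int_\tau^tp}\lesssim\e^{-2\nu^{1/3}(t-\tau)}$. So \eqref{eq:duh} and \eqref{eq:lin1} give
\[
\theta\cA|\hU(t)|\lesssim\mathcal K(t,0)\jap\xi^s|\widehat u(0)|+\int_0^t\mathcal K(t,\tau)(g_1+g_2)\,\dd\tau,\qquad\mathcal K(t,\tau):=\e^{-\frac\nu2\int_\tau^tp-\nu^{1/3}(t-\tau)}.
\]
The $L^\infty_t$ bound follows from $\mathcal K\le1$ and $\norm{\mathcal K(t,\cdot)}_{L^2}\le\nu^{-1/6}$.

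For the dissipative norm we use $\nu\int_\tau^\infty p\,\e^{-\nu\int_\tau^tp}\dd t\le1$. The datum and $g_1$ are then handled by Minkowski's inequality. For $g_2$ we first apply
\[
\Big(\int_0^t\mathcal Kg_2\,\dd\tau\Big)^2\le\nu^{-\frac13}\int_0^t\e^{-\nu\int_\tau^tp}g_2^2\,\dd\tau.
\]

Finally, \eqref{eq:duh}, \eqref{eq:lin2} and Fubini's theorem give
\[
\int_0^T\theta^{\frac12}\jap\xi^{s-1}|\hU^2|\,\dd t\lesssim\jap\xi^s|\widehat u(0)|+\int_0^T\theta^{-\frac12}(g_1+g_2)\,\dd\tau,
\]
and $\norm{\theta^{-1/2}}_{L^2_t}\le\nu^{-1/6}$. Taking $L^2_\xi$ norms finishes the proof.
\end{proof}

\begin{proposition}\label{prop:neq}
With $F$ as in \eqref{eq:w},
\[
\cN_{\neq}\lesssim\eps+\nu^{-\frac23}\cN^2,\qquad\norm{\theta\jap\zeta^s\widehat F}_{L^2_\zeta L^1_t}\lesssim\nu^{-\frac23}\cN^2.
\]
\end{proposition}

\begin{proof}
We have $\widehat{U\cdot\nabla_LU}(\xi)=i\int(\hU(\xi')\cdot\xi''_t)\,\hU(\xi'')\,\dd\xi'$. Pairs with $k'=k''=0$ contribute neither to the nonzero modes nor to $F$, so we omit them. By \eqref{eq:subadd} and $\fk\le\jap{\xi_\lo}$,
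\[
\cA(\xi)\lesssim\jap{\xi_\lo}^{1-s}\cA'\cA''+t\,\one_{k'k''<0}\jap{\xi_\lo}^{2-s}\jap{\xi'}^{s-1}\jap{\xi''}^{s-1}.
\]
With the first term we use $|\hU(\xi')\cdot\xi''_t|\le|\hU(\xi')||\xi''_t|$. With the second we use Lemma \ref{lem:rho} in the form
\[
|\hU(\xi')\cdot\xi''_t|\le\big(|\hU(\xi')|+(1+t)|\hU^2(\xi')|\big)\rho''.
\]
So the weighted nonlinearity is bounded by a constant times $I+II$, where
\begin{align*}
I&:=\int\jap{\xi_\lo}^{1-s}\big(\cA|\hU|\big)(\xi')\,\big(|\xi_t|\cA|\hU|\big)(\xi'')\,\dd\xi',\\
II&:=\int\jap{\xi_\lo}^{2-s}\,t\jap{\xi'}^{s-1}\big(|\hU_{\neq}|+\jap t|\hU^2_{\neq}|\big)(\xi')\,\big(\cA|\hU_{\neq}|\big)(\xi'')\,\dd\xi'.
\end{align*}

In $I$, at least one factor is a nonzero mode. We apply \eqref{eq:young} at each time, and place the first factor in $L^\infty_tL^2_\xi$ and the second in $L^2_tL^2_\xi$. This gives $\norm{\theta I}_{L^2_\xi L^2_t}\lesssim\nu^{-1/2}\cN^2$. If $k=0$, both factors are nonzero modes, so the same bound holds with $\theta^2$ in place of $\theta$. Hence
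\[
\norm{\one_{k=0}\,\theta I}_{L^2_\xi L^1_t}\le\norm{\theta^{-1}}_{L^2_t}\norm{\one_{k=0}\,\theta^2I}_{L^2_\xi L^2_t}\lesssim\nu^{-\frac23}\cN^2.
\]

In $II$ we integrate in time first, and then apply \eqref{eq:young} with $n=s-2>\frac32$. We obtain
\[
\norm{\theta\,II}_{L^2_\xi L^1_t}\lesssim\Big(\int_0^\infty t\,\theta^{-1}\dd t+\sup_{t\ge0}t\jap t\theta^{-\frac12}\Big)\cN_{\neq}^2\lesssim\nu^{-\frac23}\cN^2.
\]
These bounds and Lemma \ref{lem:duh} give both claims.
\end{proof}

\subsection{Zero modes}\label{sec:zero}
For a symbol $\mathfrak a$ on triads we write
\[
\cT_{\mathfrak a}(f,g,\tilde g):=\sum_{\iota_1,\iota_2,\iota_3}\int_{\zeta_1+\zeta_2+\zeta_3=0}\mathfrak a\,f_{\iota_1}(\zeta_1)g_{\iota_2}(\zeta_2)\tilde g_{\iota_3}(\zeta_3).
\]

\begin{lemma}[Energy flux]\label{lem:flux}
There is a symmetric symbol $\fm$ with $|\fm|\lesssim K^{2s-1}|\sd|$ such that
\[
\frac12\frac{\dd}{\dd t}\norm w_{H^s}^2+\nu\norm{\nabla w}_{H^s}^2=\cT_\fm(a,a,a)+\jap{F,w}_{H^s}.
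\]
\end{lemma}

\begin{proof}
Put $\lambda_j=\iota_j|\zeta_j|$, $\psi_j=\jap{\zeta_j}^{2s}$ and $\bh_j=\bh_{\iota_j}(\zeta_j)$. Up to a gradient, $w\cdot\nabla w$ equals $(\nabla\times w)\times w$. The cubic term therefore has symbol $-\psi_1\lambda_2\det(\bh_1,\bh_2,\bh_3)$. Its symmetrization is
\[
\fm=-\tfrac16\det(\bh_1,\bh_2,\bh_3)\big[(\psi_1-\psi_2)(\lambda_2-\lambda_3)+(\psi_2-\psi_3)(\lambda_2-\lambda_1)\big].
\]
The vectors $n(\zeta_j)$ are coplanar, and $\det(\vec e_1,n(\zeta_j),n(\zeta_{j+1}))=\sd/(|\zeta_j||\zeta_{j+1}|)$. Hence
\[
\det(\bh_1,\bh_2,\bh_3)=-2^{-\frac32}\,\sd\,\frac{\lambda_1+\lambda_2+\lambda_3}{\lambda_1\lambda_2\lambda_3}.
\]
Suppose $\sd\ne0$ and $|\zeta_1|\ge|\zeta_2|\ge|\zeta_3|$. Then $|\psi_1-\psi_2|\lesssim K^{2s-1}\kappa$, and so
\[
|\fm|\lesssim\frac{|\sd|}{K^2\kappa}\big(\kappa+|\lambda_1+\lambda_2|\big)K^{2s}\big(\kappa+|\lambda_1-\lambda_2|\big).
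\]
One of the numbers $|\lambda_1\pm\lambda_2|$ is at most $\kappa$, and the other is at most $2K$. The bound follows.
\end{proof}

We regularize the normal form at the scale $\mu:=\nu^{2/3}K$, and define
\begin{equation}\label{eq:n}
\fn:=\frac{\fm\,\one_{K\le\nu^{-1/3}}}{\mu-i\Phi},\qquad R:=\frac{\mu^{1/2}(|\Phi|+\Gamma)^{1/2}}{\mu+|\Phi|}.
\end{equation}
Lemmas \ref{lem:null} and \ref{lem:flux} give
\begin{equation}\label{eq:nbd}
|\fn|\lesssim\nu^{-\frac13}K^{2s+1}\kappa^{\frac12}R\,\one_{K\le\nu^{-1/3}}\one_{\sd\neq0}.
\end{equation}

\begin{lemma}[Trilinear bound]\label{lem:tri}
Fix the signs, and let $\Sigma$ be the set of triads with $\sd\ne0$ and $|\zeta_1|\ge|\zeta_2|\ge|\zeta_3|$. For $f_j\ge0$,
\[
\int_\Sigma\kappa^{\frac12}R\,f_1(\zeta_1)f_2(\zeta_2)f_3(\zeta_3)\lesssim\norm{f_1}_{L^2}\norm{f_2}_{L^2}\norm{\jap\zeta^2f_3}_{L^2}.
\]
\end{lemma}

\begin{proof}
We have $R\le1+R_1+R_2$, where $R_j=(\mu|c_j-c_3|)^{1/2}/(\mu+|\Phi|)$. The term $1$ is covered by Young's inequality, since $\jap\zeta^{-3/2}\in L^2(\RR\times\ZZ)$.

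Consider $R_1$. Fix $l_1,l_2,l_3$ and $\eta_2$, and regard $\Phi$ as a function of $\eta_3$, with $\eta_1=-\eta_2-\eta_3$. Its derivative is $c_3-c_1$. We claim that this changes sign at most eight times. If $l_1l_3=0$, it equals $c_3$ or $-c_1$ and changes sign at most once. Otherwise its zeros are roots of the polynomial $l_1^2\eta_1^2|\zeta_3|^6-l_3^2\eta_3^2|\zeta_1|^6$, which has degree at most $8$. If this polynomial is trivial, then $c_1\equiv\pm c_3$ by analyticity, so $c_3-c_1$ is $0$ or $2c_3$. This proves the claim.

On $\Sigma$ we have $\mu\sim\mu_2:=\nu^{2/3}|\zeta_2|$, which does not depend on $\eta_3$. Changing variables on each interval of monotonicity of $\Phi$, we find
\[
\int\one_\Sigma R_1^2\,\dd\eta_3\lesssim\int_\RR\frac{\mu_2\,\dd\Phi}{(\mu_2+|\Phi|)^2}=2.
\]
Put $\tilde f_3=|\zeta|^{1/2}f_3$. By the Cauchy-Schwarz inequality,
\[
\iint\one_\Sigma R_1f_1f_2\tilde f_3\,\dd\eta_2\dd\eta_3\le\Big(\iint\one_\Sigma R_1^2f_2^2\Big)^{\frac12}\Big(\iint f_1^2\tilde f_3^2\Big)^{\frac12}\lesssim\norm{f_1}_{L^2_\eta}\norm{f_2}_{L^2_\eta}\norm{\tilde f_3}_{L^2_\eta}.
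\]
We sum over the $l_j$, using $\sum_l\norm{\tilde f_3(\cdot,l)}_{L^2_\eta}\lesssim\norm{\jap\zeta^2f_3}_{L^2}$. For $R_2$ we exchange the indices $1$ and $2$.
\end{proof}

\begin{proposition}\label{prop:zero}
We have $\cN_0^2\lesssim\eps^2+\nu^{-2/3}\cN^3$.
\end{proposition}

\begin{proof}
Let $\mathcal E=\frac12\norm w_{H^s}^2+\operatorname{Re}\cT_\fn(a,a,a)$. On $\{K\le\nu^{-1/3}\}$ we have $\fm+i\Phi\fn=\mu\fn$. So \eqref{eq:a} and Lemma \ref{lem:flux} give
\begin{equation}\label{eq:mod}
\frac{\dd\mathcal E}{\dd t}+\nu\norm{\nabla w}_{H^s}^2=\operatorname{Re}\big[\cT_{\mathfrak r}(a,a,a)+3\cT_\fn(N,a,a)+3\cT_\fn(F,a,a)\big]+\jap{F,w}_{H^s},
\end{equation}
where
\[
\mathfrak r:=\fm\,\one_{K>\nu^{-1/3}}+\Big(\mu-\nu\sum_j|\zeta_j|^2\Big)\fn.
\]
In what follows, powers of $K$ are shared between the two longest frequencies. These are comparable to $K$ and have length at least $1$.

\emph{The correction.} By \eqref{eq:nbd}, $K\le\nu^{-1/3}$ and Lemma \ref{lem:tri},
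\begin{equation}\label{eq:corr}
\cT_{|\fn|}(|f|,|g|,|\tilde g|)\lesssim\nu^{-\frac23}\norm{\jap\zeta^sf}_{L^2}\norm{\jap\zeta^sg}_{L^2}\norm{\jap\zeta^s\tilde g}_{L^2}.
\end{equation}
Thus $\big|\mathcal E-\frac12\norm w_{H^s}^2\big|\lesssim\nu^{-2/3}\cN^3$ on $[0,T]$.

\emph{The cubic remainder.} On the support of $\fn$ we have $\nu K^2\le\mu$. For $K>\nu^{-1/3}$ we have $|\fm|\lesssim K^{2s}\kappa\le\nu^{2/3}K^{2s+2}\kappa$. Therefore
\[
|\mathfrak r|\lesssim K^{2s+2}\big(\nu^{\frac23}\kappa+\nu^{\frac13}\kappa^{\frac12}R\big)\one_{\sd\ne0}.
\]
Young's inequality and Lemma \ref{lem:tri} yield $|\cT_{\mathfrak r}(a,a,a)|\lesssim\nu^{1/3}\norm w_{H^s}\norm{\nabla w}_{H^s}^2$. The time integral of this is $O(\nu^{-2/3}\cN^3)$.

\emph{The quartic term.} One of the two factors $a$ carries a frequency comparable to $K$, and it takes the extra derivative in \eqref{eq:nbd}. Since $\norm{w\cdot\nabla w}_{H^s}\lesssim\norm w_{H^s}\norm{\nabla w}_{H^s}$, we get
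\[
|\cT_\fn(N,a,a)|\lesssim\nu^{-\frac13}\norm w_{H^s}^2\norm{\nabla w}_{H^s}^2.
\]
The time integral of this is $O(\nu^{-4/3}\cN^4)$, and $\nu^{-4/3}\cN^4\le\nu^{-2/3}\cN^3$.

\emph{The forcing.} By \eqref{eq:a}, $|a_\iota(t)|\le|a_\iota(0)|+\int_0^t(|N_\iota|+|F_\iota|)$. Together with Proposition \ref{prop:neq} and $\eps\lesssim\cN$, this gives
\[
\norm{\theta^{-\frac12}\jap\zeta^sa}_{L^2_\zeta L^\infty_t}\lesssim\eps+\nu^{-\frac16}\norm{w\cdot\nabla w}_{L^2_tH^s}+\nu^{-\frac23}\cN^2\lesssim\cN.
\]
In the last two terms of \eqref{eq:mod} we integrate in time first. We pair $\int_0^T\theta|\widehat F|\,\dd t$ with one or two factors $\sup_t\theta^{-1/2}|a|$. By Proposition \ref{prop:neq} and \eqref{eq:corr},
\[
\int_0^T|\jap{F,w}_{H^s}|+|\cT_\fn(F,a,a)|\,\dd t\lesssim\nu^{-\frac23}\cN^3+\nu^{-\frac43}\cN^4\lesssim\nu^{-\frac23}\cN^3.
\]
Integrating \eqref{eq:mod} in time proves the proposition.
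\end{proof}

\section{Growth above the threshold}\label{sec:inst}
We now prove Theorem \ref{thm:inst}. Constants may depend on $\beta,s,\delta$, and $\nu$ is small in terms of them.

\subsection{Preliminaries}
Set
\begin{gather*}
\eta_*=\nu^{-\frac13},\qquad\Lambda=\lceil(\log\eta_*)^2\rceil,\qquad T=\eta_*/\Lambda,\qquad G=\nu^{-\frac\delta7},\\
D=TG^{-2},\qquad J=T^{\frac12}G^5,\qquad M=\Big\lceil\frac{7(s+2)}{3\delta}\Big\rceil,\qquad\sigma=\Lambda^{-5M-9}.
\end{gather*}
Here $M$ is the number of echoes and does not depend on $\nu$. Up to logarithms, $G$ is the gain per echo. We have
\[
\log T\le\Lambda^{\frac12},\qquad G^{14}\le T,\qquad G^M\ge\eta_*^{s+2}.
\]

Fix an even function $0\le\phi\in C_c^\infty(-1,1)$ with $\int\phi=1$. The datum is $u(0)=\sigma(u_{\rm bg}+u_{\rm seed})$. The background has only the modes
\[
\widehat u_{\rm bg}(\pm1,\eta,0)=GT^{-2}\phi(\eta)\,\vec e_3.
\]
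The seed is the real field with only the modes $(k,l)=\pm(\Lambda+M,1)$. At $(\Lambda+M,\eta,1)$ it is determined through \eqref{eq:rec} by
\[
q=A_0\,\phi(\eta-\eta_*),\qquad\omega=0,\qquad A_0:=(G^{M+1}TJ)^{-1}.
\]
The symbols relating $q$ to the velocity have bounded $\eta$-derivatives near $\eta_*$, uniformly in $\nu$. Hence
\begin{equation}\label{eq:size}
\norm{u(0)}_{H^s\cap W^{s,1}}\lesssim\sigma\big(GT^{-2}+\eta_*^sA_0\big)\ll\nu^{\frac23-\delta}.
\end{equation}

We use frequency coordinates adapted to this datum:
\[
m:=k-(\Lambda-1)l,\qquad[\xi]:=1+|m|+|l|+|\eta-\eta_*l|,\qquad\cF:=\{\xi:|\eta-\eta_*l|\le D\}.
\]
The background has $(m,l)=\pm(1,0)$ and the seed has $(m,l)=\pm(M+1,1)$. The bracket $[\cdot]$ is subadditive, and $|k|+|l|\le\Lambda[\xi]$. In this section $\xi_\lo$ denotes whichever of $\xi',\xi''$ has the smaller bracket.

For $\xi\in\cF$ and $0\le t\le T$ define
\[
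\varrho:=\begin{cases}1+|k|,&l=0\text{ and }t\ge D,\\\rho,&\text{otherwise},\end{cases}\qquad
\gamma(l):=\begin{cases}T^2G^{-2},&l=0,\\TJ^{|l|},&l\ne0,\end{cases}\qquad
\varpi:=\varrho\,G^{|m|}\gamma(l).
\]
Then $\varrho\le\rho\le\varrho+D\one_{l=0}$ and $\varpi\ge TJ$. If $l=0$, then $|\eta|\le D$, so $\rho$ is constant for $t\ge D$. Consequently \eqref{eq:lin1} remains true on $\cF$ with $\varrho$ in place of $\rho$.

\begin{lemma}[Product estimate]\label{lem:weight}
If $\xi',\xi''$ and $\xi=\xi'+\xi''$ lie in $\cF$, and $0\le t\le T$, then
\[
T\varpi(\xi)\lesssim\Lambda[\xi_\lo]\,\varpi(\xi')\varpi(\xi'').
\]
\end{lemma}

\begin{proof}
Let $\Theta=TG^{|m|-|m'|-|m''|}\gamma(l)/(\gamma(l')\gamma(l''))$. We must show $\Theta\varrho(\xi)\lesssim\Lambda[\xi_\lo]\varrho'\varrho''$. From the definitions and $J^2\ge T$,
\[
\Theta\le G^{|m|-|m'|-|m''|}\times\begin{cases}D^{-1},&l'l''=0,\\J^{|l|-|l'|-|l''|},&l'l''\ne0,\ l\ne0,\\1,&l'l''\ne0,\ l=0.\end{cases}
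\]
In particular $\Theta\le1$. By \eqref{eq:subadd},
\[
\varrho(\xi)\le\varrho'+\varrho''+2D\,\one_{l'l''=0}+T\fk\,\one_{k'k''<0},\qquad\fk\le\Lambda[\xi_\lo].
\]
The first three terms are acceptable. So is the last one if $\Theta\le1/T$ or $\varrho'\varrho''\ge T/2$.

Call a frequency \emph{active} if $l=0$ or $\rho<T/2$. It remains to treat the case where $k'k''<0$ and both $\xi'$ and $\xi''$ are active.

Suppose a frequency in $\cF$ has $l\ge1$ and $m\le0$. Then $\eta\ge T/2$ and $\eta-kT=(\eta-\eta_*l)+T(l-m)\ge T/2$. So $\rho\ge T/2$ on $[0,T]$, and the frequency is not active. By symmetry, $k$, $m$ and $l$ have the same sign for every active frequency with $l\neq0$. For $l=0$ we have $k=m$. It follows that $m'm''<0$, and therefore
\[
|m|-|m'|-|m''|=-2\min(|m'|,|m''|)\le-2.
\]
There are four cases.
\begin{itemize}
\item If $l'l''=0$, then $\Theta\le G^{-2}D^{-1}=1/T$.
\item If $l'l''\ne0$ and $l\ne0$, then $l'l''<0$, and so $\Theta\le J^{-2}\le1/T$.
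\item If $l'l''\ne0$, $l=0$ and $t\ge D$, then $\varrho(\xi)=1+|k|\le\varrho'+\varrho''$, which suffices.
\item Let $l'l''\ne0$, $l=0$ and $t<D$. As $\xi'$ is active, $|\eta'-k'\tau|<T/2$ for some $\tau\le D$. Then $|k'|D\ge(\Lambda-1)T|l'|$, whence $|m'|\ge(G^2-1)(\Lambda-1)\ge G$. The same holds for $m''$, so $\Theta\le G^{-2G}\le1/T$.\qedhere
\end{itemize}
\end{proof}

\subsection{The approximate solution}
Let
\[
g(t):=\frac1\Lambda\bigg(\frac1T+\sum_{(m,l):\,k\ne0}\frac{(1+|m|+|l|)^{-3}}{\jap{t-\eta_*l/k}}\bigg),\qquad\lambda(t):=2-\int_0^tg.
\]
Since $\int_0^Tg\lesssim\Lambda^{-1}\log T$, we have $1\le\lambda\le2$ on $[0,T]$. Let $\cY$ be the space of fields on $[0,T]$ with $\hU$ supported in $\cF$ and $\hU\perp\xi_t$, with norm
\[
\norm U_\cY:=\norm{\cW\hU}_{L^2_\xi L^\infty_t}+\norm{g[\xi]\cW\hU}_{L^2_\xi L^1_t},\qquad\cW:=\varpi\,[\xi]^7\e^{\lambda(t)[\xi]}.
\]
We write $\cB_\cF$ for $\cB$ followed by the Fourier projection onto $\cF$.

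\begin{lemma}\label{lem:bil}
The linear evolution $U_1$ of $u_{\rm bg}+u_{\rm seed}$ satisfies $\norm{U_1}_\cY\lesssim1$. Moreover,
\[
\norm{\cB_\cF(U,V)}_\cY\lesssim\Lambda^3\norm U_\cY\norm V_\cY.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:lin1} for $\varrho$,
\[
\cW(t)|S(t,\tau)v|\lesssim\e^{-[\xi]\int_\tau^tg}\,\cW(\tau)|v|,\qquad\text{and}\qquad\int_\tau^Tg[\xi]\,\e^{-[\xi]\int_\tau^tg}\,\dd t\le1.
\]
Hence the solution of the linear problem with datum $u_{\rm in}$ and force $f$ has $\cY$ norm at most a constant times $\norm{\cW(0)\widehat u_{\rm in}}_{L^2}+\norm{\cW\widehat f}_{L^2_\xi L^1_t}$.

On the support of the datum, $[\xi]\lesssim1$. For the background, $\varpi(0)\sim T^2/G$. For the seed, $\varpi(0)=\rho(0)/A_0$, and $\rho(0)|\widehat u_{\rm seed}|\lesssim|q|$ by \eqref{eq:rec}. This proves the first claim.

For the second claim, let $r(t,\xi)=T^{-1}+\one_{k\ne0}\jap{t-\eta/k}^{-1}$. If $\xi\in\cF$ and $v\perp\xi_t$, then
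\[
|v^2|\le\varkappa|\xi_t|^{-1}|v|\lesssim r|v|.
\]
Indeed, this is immediate if $|l|\le|k|$, while for $|l|>|k|$ we have $|h|\ge|l|(\eta_*-T)-D\ge|l|T$. We also have $\varkappa''\le\Lambda[\xi'']$ and $|h''|\lesssim\Lambda T[\xi'']$. Therefore
\[
|\hU(\xi')\cdot\xi''_t|\lesssim\Lambda T\,r(t,\xi')\,[\xi'']\,|\hU(\xi')|.
\]
Combining this with Lemma \ref{lem:weight}, we get for $\xi\in\cF$
\[
\cW|\widehat{U\cdot\nabla_LV}|(\xi)\lesssim\Lambda^2\int[\xi_\lo]^{-6}\,r(t,\xi')\,[\xi'']\,\big(\cW|\hU|\big)(\xi')\big(\cW|\widehat V|\big)(\xi'')\,\dd\xi'.
\]

Where $[\xi'']\le[\xi']$, the kernel is $[\xi'']^{-5}r(t,\xi')$. We place both factors in $L^\infty_t$ and use $\int_0^Tr\,\dd t\lesssim\Lambda$.

Where $[\xi']<[\xi'']$, we use $r(t,\xi')\lesssim\Lambda g(t)[\xi']^4$. This follows from $\jap{t-\eta_*l/k}\lesssim[\xi]\jap{t-\eta/k}$. The kernel is then at most a constant times $\Lambda[\xi']^{-2}g(t)[\xi'']$, and we use the second part of $\norm V_\cY$.

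Since $\norm{[\xi]^{-2}}_{L^2_\xi}\lesssim1$, Young's inequality finishes both cases.
\end{proof}

Define $U_n=\sum_{i=1}^{n-1}\cB_\cF(U_i,U_{n-i})$ for $n\ge2$. The Catalan numbers grow at most like $4^n$, so Lemma \ref{lem:bil} gives
\begin{equation}\label{eq:Un}
\norm{U_n}_\cY\le(C\Lambda^3)^n.
\end{equation}
The series $U_\app:=\sum_{n\ge1}\sigma^nU_n$ therefore converges in $\cY$. It is real and satisfies
\begin{equation}\label{eq:app}
U_\app=\sigma U_1+\cB_\cF(U_\app,U_\app),\qquad\norm{U_\app}_\cY\le1.
\end{equation}

\begin{lemma}[The exact solution]\label{lem:exact}
The solution $U$ with datum $u(0)$ is smooth on $[0,T]$, and
\[
\sup_{t\le T}\norm{U(t)-U_\app(t)}_{L^2}\le\e^{-D/3}.
\]
\end{lemma}

\begin{proof}
Let $\norm V_*=\norm{\widehat V}_{L^1}+\norm{\widehat V}_{L^2}$, which is an algebra norm. Lemma \ref{lem:rho} and \eqref{eq:lin1} give $|S(t,\tau)|\lesssim\jap{t-\tau}$. Since $\xi_t$ is affine in $t$, we also have $\int_\tau^tp\ge\frac14(t-\tau)|\xi_\tau|^2$. Writing the nonlinearity in divergence form, we obtain
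\begin{equation}\label{eq:crude}
\norm{\cB(V,V')(t)}_*\lesssim\nu^{-\frac12}\int_0^t\frac{\jap{t-\tau}}{(t-\tau)^{1/2}}\norm{V(\tau)}_*\norm{V'(\tau)}_*\,\dd\tau.
\end{equation}
We look for $U=U_\app+\mathcal R$, where
\[
\mathcal R=\cB(U_\app,\mathcal R)+\cB(\mathcal R,U_\app)+\cB(\mathcal R,\mathcal R)+(\cB-\cB_\cF)(U_\app,U_\app).
\]
We use the norm $\sup_{t\le T}\e^{-t/G^3}\norm{\mathcal R(t)}_*$. The kernel in \eqref{eq:crude} then contributes a factor $O(\nu^{-1/2}G^{9/2})$.

By \eqref{eq:app} and $\varpi\ge TJ$,
\[
\norm{\e^{[\xi]}\hU_\app(t)}_{L^1\cap L^2}\lesssim T^{-\frac32}G^{-5}.
\]
So the part that is linear in $\mathcal R$ has operator norm $O(\Lambda^{3/2}G^{-1/2})=o(1)$. The quadratic part has norm $O(\nu^{-1/2}G^{9/2}\e^{D/G})$, because $T/G^3=D/G$. Outside $\cF$ we have $1\le\e^{-D}\e^{[\xi']}\e^{[\xi'']}$, so the source term is $O(\nu^{-1/2}T^{3/2}\e^{-D})$.

As $D$ exceeds a positive power of $\nu^{-1}$, the contraction principle gives a solution $\mathcal R$ in the ball of radius $\e^{-D/2}$. It satisfies $\norm{\mathcal R(t)}_*\le\e^{-D/3}$ on $[0,T]$.

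By \eqref{eq:crude}, solutions of \eqref{eq:duh} that are bounded in $\norm\cdot_*$ are unique. Thus $U_\app+\mathcal R$ agrees with the local smooth solution. Since it is bounded in $L^\infty$, the smooth solution extends to $[0,T]$.
\end{proof}

\subsection{The echo chain}
Each $U_n$ is a sum of $n$-linear expressions in the four pieces of the datum. Their labels $(m,l)\in\{\pm(1,0),\pm(M+1,1)\}$ add under interaction. For $0\le j\le M$, the label $(M+1-j,1)$ does not occur for $n\le j$. For $n=j+1$ it arises only from one copy of $(M+1,1)$ and $j$ copies of $(-1,0)$. Interactions among background pieces alone vanish, because they point along $\vec e_3$ and do not depend on $z$. The projection onto $\cF$ has no effect at these orders.

For $0\le j\le M$ put
\[
k_j=\Lambda+M-j,\qquad t_j=\eta_*/k_j,\qquad\phi_j=\phi^{*(j+1)}(\cdot-\eta_*),\qquad V_j(t,\eta)=\e^{\nu\int_0^tp}\,\hU_{j+1}(t,k_j,\eta,1).
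\]
Then
\[
t_M=T,\qquad0\le T-t_j\lesssim T/\Lambda,\qquad k_j(t_j-t_{j-1})=t_{j-1}.
\]
The function $V_0$ is the inviscid linear evolution of the seed. For $j\ge1$, $V_j$ solves the inviscid linear problem with zero datum and force
\begin{equation}\label{eq:force}
f=-\frac{iG}{T^2}\int\phi(\eta-\eta')\,\mathsf e\,\Big[V_{j-1}+\big((t+\eta-\eta')V_{j-1}^2-V_{j-1}^1\big)\vec e_3\Big](t,\eta')\,\dd\eta'.
\end{equation}
Here $\mathsf e=\mathsf e(t,\eta,\eta')$ is the ratio of the three heat factors. All frequencies involved have $|\xi_t|\lesssim\eta_*$, so $\mathsf e=1+O(\nu\eta_*^2T)=1+O(\Lambda^{-1})$. The function $V_j$ is supported in $|\eta-\eta_*|\le M+1$, and there $p\sim\Lambda^2\jap{t-t_j}^2$.

\begin{proposition}\label{prop:chain}
Let $A_j=\big(i\pi(1-\beta)G\Lambda^{-2}\big)^jA_0$, and let $q_j,\omega_j$ be the unknowns associated with $V_j$. For $0\le j\le M$, $0\le t\le T$ and $\tau=t-t_j$,
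\begin{align}
|q_j|&\lesssim|A_j|\phi_j\,(1+\tau_+/\Lambda),\label{eq:c1}\\
|\omega_j|&\lesssim|A_j|\phi_j\,\big(\Lambda^{-2}\one_{\tau\ge0}+\Lambda\jap\tau^{-1}\big),\label{eq:c2}\\
q_j&=A_j\phi_j\,\big(1+O(\Lambda^{-\frac12})\big)\qquad\text{if }|\tau|\le\Lambda^{\frac12}.\label{eq:c3}
\end{align}
\end{proposition}

\begin{proof}
We integrate \eqref{eq:qw} with $l=1$ and $\omega_j(0)=0$. This gives the Volterra equation
\begin{equation}\label{eq:volt}
q_j(t)=Q_j(t)-\alpha^2\int_0^t(t-t')\frac{q_j(t')}{p(t')}\,\dd t'.
\end{equation}
Here $Q_0=A_0\phi_0$. For $j\ge1$, $Q_j(t)=\int_0^t\big(F_q-i\beta(t-t')F_\omega\big)\dd t'$, that is,
\begin{equation}\label{eq:Q}
Q_j(t)=\int_0^t\Big[-\varkappa^2f^2+\big(k_jh(t')+\beta(t-t')\big)f^1+\big(h(t')-\beta k_j(t-t')\big)f^3\Big]\dd t'.
\end{equation}
Consider the statement
\begin{equation}\label{eq:H}
\begin{gathered}
\sup_{t\le T}|Q_j|\lesssim|A_j|\phi_j,\qquad\int_0^T|F_\omega|\,\dd t\lesssim\frac\Lambda T|A_j|\phi_j,\\
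Q_j=A_j\phi_j\big(1+O(\Lambda^{-\frac12})\big)\quad\text{if }|t-t_j|\le\Lambda^{\frac12}.
\end{gathered}
\end{equation}
It is trivially true for $j=0$. We argue by induction, in two steps.

\emph{Step 1: \eqref{eq:H} implies \eqref{eq:c1}--\eqref{eq:c3}.} Let $\tau'=t'-t_j$, so that $t-t'\le\tau_++\tau'_-$. Using $\log T\le\Lambda^{1/2}$, we find
\[
\int_0^t(t-t')\frac{1+\tau'_+/\Lambda}{p(t')}\,\dd t'\lesssim\frac{\tau_++\log T}{\Lambda^2}\lesssim\frac{1+\tau_+/\Lambda}\Lambda.
\]
So the integral operator in \eqref{eq:volt} has norm $O(\Lambda^{-1})$ with respect to $\sup_t|q|/(1+\tau_+/\Lambda)$. This gives \eqref{eq:c1} and \eqref{eq:c3}. In particular,
\begin{equation}\label{eq:V2}
|V_j^2|\lesssim|A_j|\phi_j\,\Lambda^{-2}\big(\jap\tau^{-2}+\one_{\tau\ge0}\Lambda^{-1}\jap\tau^{-1}\big).
\end{equation}
Now \eqref{eq:c2} follows from $|\omega_j|\lesssim\int_0^t\big(|V_j^2|+|F_\omega|\big)$ and $T^{-1}\lesssim\jap\tau^{-1}$.

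\emph{Step 2: \eqref{eq:c1}--\eqref{eq:c3} for $j-1$ imply \eqref{eq:H} for $j$.} In this step we write $V=V_{j-1}$, $\tau=t-t_{j-1}$ and $\mathsf A=|A_{j-1}|\phi_{j-1}$. Let $\chi(t)=1+\Lambda(T-t)/T$, so that $\chi\lesssim1+\Lambda\tau_-/T\lesssim\Lambda$.

By \eqref{eq:V2},
\[
\int_0^T|V^2|\,\dd t\lesssim\Lambda^{-2}\mathsf A,\qquad\int_{|\tau|>\Lambda^{1/2}}\chi|V^2|\,\dd t\lesssim\Lambda^{-\frac52}\mathsf A.
\]
By \eqref{eq:rec}, \eqref{eq:c2} and \eqref{eq:V2},
\[
\Lambda|V^1|+|V^3|\lesssim|h||V^2|+\Lambda^{-1}|\omega_{j-1}|\lesssim\mathsf A\big(\jap\tau^{-1}+\Lambda^{-2}\one_{\tau\ge0}\big).
\]
The set $\{\tau\ge0\}\cap[0,T]$ has length $O(T/\Lambda)$. Hence
\[
\int_0^T\chi\big(\Lambda|V^1|+|V^3|\big)\dd t\lesssim\big(\Lambda\log T+T\Lambda^{-3}\big)\mathsf A\lesssim T\Lambda^{-3}\mathsf A.
\]

Split \eqref{eq:force} as $f=f_{\rm m}\vec e_3+f_{\rm e}$. The main part $f_{\rm m}$ is the term containing $(t+\eta-\eta')V^2$, restricted to $|\tau|\le\Lambda^{1/2}$. We have $\phi*\phi_{j-1}=\phi_j$ and $|A_j|\sim G\Lambda^{-2}|A_{j-1}|$. So the three integral bounds above give
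\begin{equation}\label{eq:err}
\int_0^T\Big[\Lambda^2|f^2_{\rm e}|+T\chi\big(\Lambda|f^1_{\rm e}|+|f^3_{\rm e}|\big)\Big]\dd t\lesssim\Lambda^{-\frac12}|A_j|\phi_j.
\end{equation}
For $t'\le t\le T$ we have $|h(t')|+k_j(t-t')\lesssim T\chi(t')$. Therefore $f_{\rm e}$ contributes $O(\Lambda^{-1/2}|A_j|\phi_j)$ to \eqref{eq:Q}.

On the support of $f_{\rm m}$ we have $\chi\lesssim1$ and $t+\eta-\eta'=T(1+O(\Lambda^{-1}))$. There $V^2=-q_{j-1}/p$ is described by \eqref{eq:c3}, and
\[
\int_{|\tau|\le\Lambda^{1/2}}\frac{\dd t}p=\frac\pi{\Lambda^2}\big(1+O(\Lambda^{-\frac12})\big).
\]
Consequently,
\[
\int|f_{\rm m}|\,\dd t\lesssim\frac{|A_j|\phi_j}T,\qquad\int f_{\rm m}\,\dd t=\frac{i\pi G}{T\Lambda^2}A_{j-1}\phi_j\big(1+O(\Lambda^{-\frac12})\big).
\]
Together with \eqref{eq:err} and $|F_\omega|\lesssim|f^1|+\Lambda|f^3|$, this proves the first line of \eqref{eq:H}.

Finally, let $|t-t_j|\le\Lambda^{1/2}$. The support of $f_{\rm m}$ lies in $[0,t]$, because $t_j-t_{j-1}\sim T/\Lambda$. For $t'$ in this support,
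\[
h(t')-\beta k_j(t-t')=(1-\beta)k_j(t_j-t_{j-1})+O(\Lambda^{\frac32})=(1-\beta)T\big(1+O(\Lambda^{-1})\big).
\]
Since $\beta\ne1$, the second line of \eqref{eq:H} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inst}]
The datum has the required size by \eqref{eq:size}, and the solution is smooth on $[0,T]$ by Lemma \ref{lem:exact}. Consider the modes $(k,l)=(\Lambda,1)$, that is $(m,l)=(1,1)$, at time $T=t_M$.

The terms $U_n$ with $n\le M$ vanish at these modes. For $n=M+1$ we use \eqref{eq:c3}. Since $p\sim\Lambda^2$ there, and the heat factor is $1+o(1)$,
\[
\norm{\hU^2_{M+1}(T,\Lambda,\cdot,1)}_{L^2_\eta}\gtrsim\Lambda^{-2}|A_M|\gtrsim\Lambda^{-2M-2}(GTJ)^{-1}.
\]
On these modes $\cW\ge GTJ$. So \eqref{eq:Un} and the choice of $\sigma$ give
\[
\sum_{n\ge M+2}\sigma^n\norm{\hU_n(T,\Lambda,\cdot,1)}_{L^2_\eta}\lesssim\sigma^{M+2}\Lambda^{3M+6}(GTJ)^{-1}=\sigma^{M+1}\Lambda^{-2M-3}(GTJ)^{-1}.
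\]
The term of order $M+1$ thus dominates. We have $(GTJ)^{-1}=T^{-3/2}G^{-6}\ge\nu^{1/2+6\delta/7}$, and Lemma \ref{lem:exact} yields, for some $c>0$,
\[
\norm{u^2_{\neq}(T)}_{L^2}=\norm{U^2_{\neq}(T)}_{L^2}\ge c\,\sigma^{M+1}\Lambda^{-2M-2}\,\nu^{\frac12+\frac{6\delta}7}-\e^{-D/3}.
\]
The factor $\sigma^{M+1}\Lambda^{-2M-2}$ is comparable to a fixed negative power of $|\log\nu|$. Hence the right-hand side exceeds $\nu^{1/2+\delta}$ for small $\nu$.
\end{proof}

\end{document}
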